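\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{{\rm M}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Long Time Behavior of Conformal Ricci Flow]{Long Time Behavior of Conformal Ricci Flow and Haslhofer's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that conformal Ricci flow on an asymptotically flat three-manifold of mass $m$ either becomes singular by time $\Lambda m^2$, where $\Lambda$ is a universal constant, or exists for all time, converges to Euclidean space and loses all of its mass. We prove Haslhofer's conjecture that the discrete version of the flow, which allows surgery, drives the mass to zero for all initial data. We also show that Ricci flow with nonnegative scalar curvature needs no surgery after time $\Lambda m^2$. On manifolds other than $\R^3$ we obtain the sharp bound $5m^2/4$ for the lifespan of conformal Ricci flow.
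\end{abstract}

\maketitle

\section{Introduction}

Let $(\M^3,g_0)$ be a scalar flat, asymptotically flat manifold. Conformal Ricci flow from $g_0$ is the system
\begin{equation}\label{crf}
\left\{\aligned
&\frac{\partial g}{\partial t}+2\Ric=-2pg,\qquad s[g(t)]=0,\\
&2\Delta p=-|\Ric|^2,\qquad p\to0\text{ at infinity},
\endaligned\right.
\end{equation}
where $s[g]$ denotes scalar curvature. Fischer \cite{Fi} introduced the flow on compact manifolds and compared it with the Navier--Stokes equations, with $p$ as the pressure. Lu, Qing and Zheng \cite{LQZ} solved \eqref{crf} for a short time and showed that it is the gradient flow of the ADM mass. When the mass is normalized to equal the usual Schwarzschild parameter, their formula reads
\begin{equation}\label{dm}
\frac d{dt}m(g(t))=-\frac1{8\pi}\int_\M|\Ric|^2.
\end{equation}
The main question about this flow is whether it reaches the minimum of the mass, which is Euclidean space \cite{SY}.

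Haslhofer \cite{H} defined a discrete version of \eqref{crf}, the \emph{mass-decreasing flow}, which exists for all time. One runs Ricci flow with surgery for a fixed time $h>0$, deforms the result conformally to a scalar flat metric, and repeats. He conjectured that the mass tends to zero, and proved this under an a priori inequality between the mass and a version of Perelman's energy. Our first result is the conjecture itself.

Below, \emph{admissible} means orientable and asymptotically flat of order $\tau\in(\frac12,1)$, with one end and with nonnegative integrable scalar curvature. Surgeries are performed with a fixed, sufficiently fine accuracy. The definitions are in Section \ref{sec2}. The constants $\Lambda$, $\epsilon_0$ and $C$ are positive and universal.

\begin{theorem}\label{A}
Let $(\M^3,g_0)$ be admissible with mass $m_0$, and let $h>0$. Then the mass-decreasing flow has no surgery after time $\Lambda m_0^2$. From then on the manifold has global harmonic coordinates, in which $g(t)$ converges uniformly to the Euclidean metric, and
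\[
m(g(t))=O(t^{-\gamma})\quad\text{as $t\to\infty$, for every }\gamma<\tau-\tfrac12 .
\]
\end{theorem}

The time $\Lambda m_0^2$ does not depend on $h$, or on the topology, curvature or Sobolev constant of $g_0$. The same proof applies to the continuous flow.

\begin{theorem}\label{B}
Let $g(t)$, $t\in[0,T)$, be a maximal conformal Ricci flow from a scalar flat admissible metric $g_0$ of mass $m_0$. Suppose that
\[
T>\Lambda m_0^2\qquad\text{or}\qquad m_0\int_\M|\Ric[g_0]|^2\le\epsilon_0 .
\]
Then $T=\infty$, $\M$ is diffeomorphic to $\R^3$, and $g(t)$ converges in $C^k(\M)$, for every $k$, to a flat metric. Moreover $m(g(t))=O(t^{-\gamma})$ for every $\gamma<\tau-\frac12$, and hence
\[
m_0=\frac1{8\pi}\int_0^\infty\!\!\int_\M|\Ric[g(t)]|^2\,d{\rm vol}[g(t)]\,dt .
\]
\end{theorem}

If a singularity does form, finitely many steps of Haslhofer's flow lead to a solution of \eqref{crf} that exists forever (Corollary \ref{continue}). Singularities are forced by topology, and in that case we find the optimal constant.

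\begin{theorem}\label{C}
Let $g(t)$, $t\in[0,T)$, be a conformal Ricci flow of initial mass $m_0$ on an admissible manifold that is not diffeomorphic to $\R^3$. Then $T\le\frac54m_0^2$. The bound is attained, and only when $g_0$ is the Schwarzschild metric on $\mathbb{RP}^3$ minus a point.
\end{theorem}

Ricci flow keeps the mass constant \cite{DM,OW}. Y. Li \cite{Li} proved that in dimension three it needs only finitely many surgeries and converges to Euclidean space. We show that the mass alone controls when this happens.

\begin{theorem}\label{D}
Ricci flow with surgery from an admissible manifold of mass $m_0$ has no surgery after time $\Lambda m_0^2$, and $|{\rm Rm}|\le Cm_0^{1/2}t^{-5/4}$ for $t>\Lambda m_0^2$.
\end{theorem}

Li's proof relies on Perelman's entropy, whose monotonicity is not available once the metric is changed conformally. We follow instead Leray's proof \cite{Le} of eventual regularity for the Navier--Stokes equations, with the mass as the energy and $\int|\Ric|^2$ as the enstrophy. To include Ricci flow we use the weighted mass. Its monotonicity under smooth Ricci flow goes back to Perelman \cite{P1} and is proved in \cite{H,DO,BO}.

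Two further facts are needed. The first is that surgery never increases the weighted mass, so that no error accumulates (Lemma \ref{surgery}). The second is a gap theorem: if the product of the mass and the rate of dissipation is small, the manifold is almost Euclidean (Proposition \ref{gap}). For the unweighted integral $\int|{\rm Rm}|^2$ this is a recent theorem of Dong and Song \cite{DS}, which answered a question of Yau. Our dissipation carries a weight that may a priori be arbitrarily small. We therefore give a complete proof, which like theirs combines the mass inequality of \cite{BKKS} with the harmonic radius estimate of \cite{Ya}.

We use the positive mass theorem and do not give a new proof of it. We do not decide whether \eqref{crf} can become singular on $\R^3$, and we do not treat compact manifolds.

Section \ref{sec2} introduces a class of flows containing the three above and proves the monotonicity formula. Section \ref{sec3} contains the gap theorem and Section \ref{sec4} the long time estimates. In Section \ref{sec5} we study the mass and complete the proofs of Theorems \ref{A}--\ref{C}.

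\section{Conformal Ricci Flow and Surgery}\label{sec2}

We begin with the behavior of conformal Ricci flow at infinity. We then define mixed flows and show that the weighted mass decreases along them.

\subsection{Conformal Ricci Flow on Admissible Manifolds}

Fix $\tau\in(\frac12,1)$. A smooth, complete, connected, orientable manifold $(\M^3,g)$ without boundary is \emph{admissible} if $s=s[g]$ is nonnegative and integrable, and the complement of a compact set has coordinates $z\in\R^3\setminus B$ in which $g-g_e\in C^k_{-\tau}$ for all $k$. Here $g_e$ is the Euclidean metric, and $F\in C^k_{-\tau}$ means $\partial^jF=O(\rho^{-\tau-j})$ for $j\le k$, where $\rho\ge1$ is a smooth extension of $|z|$. The mass is
\[
m(g)=\frac1{16\pi}\lim_{R\to\infty}\int_{|z|=R}(\partial_ig_{ij}-\partial_jg_{ii})\nu^j .
\]
It is independent of the coordinates \cite{Ba}, and positive unless $(\M,g)$ is Euclidean \cite{SY}. We assume $m_0>0$ from now on.

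All flows are smooth, with $g(t)-g_e$ bounded in each $C^k_{-\tau}$ on compact time intervals. Since $\tau>\frac12$, the integrations by parts below have no boundary terms at infinity other than those we record. We write $\|\cdot\|_r$ for the $L^r$ norm, and
\[
E=\|\Ric\|_2^2,\qquad D=\|\nabla\Ric\|_2^2 .
\]

In dimension three the Ricci tensor determines the curvature. So along \eqref{crf}, and along Ricci flow if we set $p=0$, the formulas of \cite[\S2.2]{LQZ} give
\begin{align}
(\partial_t-\Delta)\Ric&=\Ric*\Ric+\nabla^2p+(\Delta p)g,\label{ev0}\\
(\partial_t-\Delta)\nabla^k\Ric&=\sum_{i=0}^k\big(\nabla^i\Ric*\nabla^{k-i}\Ric+\nabla^ip*\nabla^{k-i}\Ric\big)+\nabla^{k+2}p*g.\label{evk}
\end{align}
Along \eqref{crf} we have $p\ge0$, and $\Ric$ is trace free and divergence free.

\begin{lemma}\label{asym}
Let $(g,p)$ be a smooth solution of \eqref{crf} on $[0,T)$, $T<\infty$, with $g(0)$ admissible. Assume that $\rho^2|\Ric|+p+\rho|\nabla p|=O(\rho^{-\tau})$ on compact time intervals, and that $\nabla^k\Ric$ and $\nabla^kp$ are bounded on $\M\times[0,T)$ for each $k\geq0$. Then $g(t)-g_e$ and $\partial_tg$ are bounded in each $C^k_{-\tau}$ on $[0,T)$.
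\end{lemma}

\begin{proof}
Constants in this proof may depend on the solution but not on $t$. The metrics $g(t)$ are uniformly equivalent and have bounded coordinate derivatives of all orders. Thus Hardy's inequality $\|v/\rho\|_2\le C\|\nabla v\|_2$ and the Green's function bound $G(x,y)\le C/d(x,y)$ hold uniformly.

Take a small $\beta\in(0,\tau-\frac12)$ and put $Z=\|\rho^{1+\beta}\Ric\|_2$. The equation for $p$ gives
\[
\int|\nabla(\rho^\beta p)|^2=\frac12\int\rho^{2\beta}p|\Ric|^2+\beta^2\int\rho^{2\beta-2}|\nabla\rho|^2p^2 .
\]
For small $\beta$, Hardy's inequality yields $\|\rho^\beta\nabla p\|_2\le CZ$. Pair \eqref{ev0} with $\rho^{2+2\beta}\Ric$. The pressure contributes $-\int\Ric(\nabla\rho^{2+2\beta},\nabla p)\le CZ^2$. Hence $(Z^2)'\le CZ^2$, and $Z$ is bounded.

Write $F=O^*(\rho^{-a})$ if $|F|\le C_\epsilon\rho^{-a+\epsilon}$ for every $\epsilon>0$. For a quantity with bounded derivatives of all orders, interpolation shows that such a bound follows from the corresponding $L^2$ bound on unit balls, and that it passes to all derivatives. So $\Ric=O^*(\rho^{-1-\beta})$. The Green's function bound and \eqref{crf} now give the case $k=0$ of
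\begin{equation}\label{claimk}
\partial^j(g-g_e),\ \partial^jp=O^*(\rho^{-\beta-j})\qquad(j\le k).
\end{equation}

Assume \eqref{claimk}. Then $\partial^j\Ric=O^*(\rho^{-\beta-j-1})$ for $j<k$. Let $a^{ij}=\sqrt{\det g}\,g^{ij}$. The expression $\partial_i(a^{ij}\partial_j\partial^kp)$ is $O^*(\rho^{-2-\beta})$ if $k=0$. If $k\ge1$, it is the divergence of a field that is $O^*(\rho^{-\beta-k-1})$. On $B(z,|z|/2)$ the matrix $a^{ij}$ tends uniformly to the identity as $|z|\to\infty$. The interior $W^{1,r}$ estimate on this ball, with $r$ arbitrarily large, therefore gives $\partial^{k+1}p=O^*(\rho^{-\beta-k-1})$.

The right side of \eqref{evk} is now bounded by $C|\nabla^k\Ric|+O^*(\rho^{-\beta-k-1})$. The maximum principle with barriers $Ce^{Ct}\rho^{-a}$ gives $\nabla^k\Ric=O^*(\rho^{-\beta-k-1})$, and the same bound follows for $\partial^{k+1}\Ric$. Differentiating \eqref{crf} $k+1$ times and integrating in $t$ proves \eqref{claimk} for $k+1$.

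Consequently $\Ric$ is bounded in each $C^k_{-2}$. By the Green's function bound and Schauder estimates, $p$ is bounded in each $C^k_{-1}$, and so is $\partial_tg$.
\end{proof}

Theorem 1.3 of \cite{LQZ} solves \eqref{crf} for a short time from any scalar flat admissible metric, by way of a solution in DeTurck gauge with $g-g_e$ bounded in $C^{2,\alpha}_{-\tau}$. Schauder estimates on unit balls, applied alternately to the elliptic and the parabolic equation, bound all its derivatives. By Lemma \ref{asym} it gives a flow in our sense. The lemma then also gives a continuation criterion: \emph{a conformal Ricci flow on $[0,T)$ with all $\nabla^k\Ric$ and $\nabla^kp$ bounded extends beyond $T<\infty$.}

\subsection{Mixed Flows}

For admissible $g$, let $\phi$ solve $8\Delta\phi=s\phi$ with $\phi\to1$ at infinity. Then $0<\phi\le1$, and $\hat g=\phi^4g$ is admissible and scalar flat. We call $\hat g$ the \emph{projection} of $g$. Its mass is
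\begin{equation}\label{drop}
m(\hat g)=m(g)-\frac1{16\pi}\int\big(8|\nabla\phi|^2+s\phi^2\big).
\end{equation}

Fix a standard cap for surgery. This is a metric $dr^2+\varphi(r)^2g_{S^2}$ on $\R^3$ with nonnegative sectional curvature and with $\varphi=1$ for $r\ge r_0$. In particular $0\le\varphi'\le1$.

\begin{definition}
Two admissible manifolds $(\M^-,g^-)$ and $(\M^+,g^+)$ are related by a $\delta$-surgery if they contain isometric copies of a closed domain $\Omega$, which contains the end and is bounded by finitely many spheres $S_j$ (at least one), such that the following holds for each $j$ after rescaling.
\begin{enumerate}
\item In $\M^-$, the sphere $S_j$ is the middle of a neck that is $\delta$-close in $C^3$ to $S^2\times(-\delta^{-1},\delta^{-1})$. These necks are disjoint.
\item In $\M^+$, it bounds a ball $B_j$ outside $\Omega$. This ball and the adjacent half neck are $\delta$-close in $C^3$ to the part $\{r<r_0+\delta^{-1}\}$ of the standard cap, with $S_j$ corresponding to $\{r=r_0\}$.
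\end{enumerate}
\end{definition}

This describes the Hamilton--Perelman surgery \cite{P2} after the compact components are discarded. For any $\delta>0$, Ricci flow with $\delta$-surgery from an admissible manifold exists for all time, stays admissible, and has finitely many surgeries on bounded time intervals. See \cite{BBM} for the construction, in which the metric is smooth up to each surgery time, and \cite{H,Li} for the asymptotically flat case. We fix a small universal $\delta_0$, subject only to Lemma \ref{surgery} and to the observation after \eqref{tools}.

\begin{definition}
A mixed flow is a family $(\M(t),g(t))$, $t\in[0,T)$, of admissible manifolds with a locally finite set of switching times. Between switching times it is a Ricci flow or a conformal Ricci flow. At a switching time it may undergo a $\delta_0$-surgery, a projection, or both.
\end{definition}

The flows in Theorems \ref{A}--\ref{D} are all mixed flows.

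\subsection{Weighted Mass under Mixed Flows}

Following \cite{H}, set
\[
\lambda(g)=\inf\int\big(4|\nabla v|^2+sv^2\big),
\]
over Lipschitz functions with $v-1\in C^1_{-\tau}$ near infinity. The minimizer $w=e^{-f/2}$ solves $4\Delta w=sw$. It satisfies $0<w\le1$ and $\lambda=\int sw$. Put $\Ric_f=\Ric+\nabla^2f$, and define the \emph{weighted mass} and the \emph{dissipation} by
\[
\mu=m-\frac\lambda{16\pi},\qquad \cE=\int|\Ric_f|^2e^{-f}.
\]
For scalar flat metrics $\mu=m$ and $\cE=E$. By \eqref{drop} and the positive mass theorem,
\begin{equation}\label{order}
0\le m(\hat g)\le\mu(g)\le m(g).
\end{equation}

\begin{lemma}\label{weighted}
We have $\cE=\int\langle\Ric_f,\Ric\rangle e^{-f}\le E$, and
\[
\int\big(|\Ric|^2+|\nabla^2f|^2+|\nabla f|^4\big)e^{-f}\le C\cE .
\]
\end{lemma}

\begin{proof}
The equation for $w$ says $s+2\Delta f-|\nabla f|^2=0$. By the Bianchi identity $e^{-f}\Ric_f$ is divergence free, which gives the first statement. Also
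\[
{\rm tr}\,\Ric_f=\tfrac12(s+|\nabla f|^2)=|\nabla f|^2-\Delta f .
\]
Since $s\ge0$, we get $|\nabla f|^2\le2\sqrt3\,|\Ric_f|$. The weighted Bochner formula then gives
\[
\int|\nabla^2f|^2e^{-f}=\int\big(({\rm tr}\,\Ric_f)^2-\Ric_f(\nabla f,\nabla f)\big)e^{-f}\le C\cE .\qedhere
\]
\end{proof}

\begin{lemma}\label{surgery}
If $\delta_0$ is small, then $\lambda(g^-)\le\lambda(g^+)$ for every $\delta_0$-surgery.
\end{lemma}

\begin{proof}
Put $\kappa=1/\sqrt2$. We first show that every positive solution $W$ of $4\Delta W=sW$ on the standard cap is radial and satisfies
\begin{equation}\label{dtn}
W'(r_0)>\kappa W(r_0).
\end{equation}
The spherical mean of $W$ is $O(e^{\kappa r})$. Since $W>0$, so is the coefficient of each spherical harmonic. A nonzero coefficient of degree $l\ge1$ increases in absolute value by the maximum principle, so it grows like $\exp(r\sqrt{\kappa^2+l(l+1)})$. Hence $W$ is radial.

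The function $y=\varphi W$ solves $y''=\kappa^2(1-\varphi'^2)\varphi^{-2}y$. So $\Phi=\varphi y'-\kappa y$ satisfies
\[
\varphi\Phi'=(\varphi'-\kappa)\Phi+\kappa\varphi'(1-\kappa\varphi')y\ge(\varphi'-\kappa)\Phi .
\]
Near the tip $\Phi\sim(1-\kappa)W(0)r>0$. Thus $\Phi>0$ for all $r>0$, which gives \eqref{dtn}.

Call $\int(4|\nabla v|^2+sv^2)$ the energy of $v$. The energy of $W$ on $\{r\le r_0\}$ is $16\pi W(r_0)W'(r_0)$. The energy of $W(r_0)e^{-\kappa x}$ on $S^2\times[0,\infty)$ is $16\pi\kappa W(r_0)^2$, which is smaller. Choose a compactly supported $\zeta(x)$ with $\zeta(0)=1$ for which $W(r_0)\zeta$ still has smaller energy.

Let $w^+$ be the minimizer for $g^+$. On the half neck of $\M^-$ beyond $S_j$, set $v_j=\zeta\cdot w^+|_{S_j}$. We claim that, for small $\delta_0$, the energy of $v_j$ is at most that of $w^+$ on $B_j$. The claim is invariant under scaling the metric and scaling $w^+$. If it failed along a sequence $\delta\to0$, we could normalize $w^+$ to be $1$ at the tip. By the Harnack inequality and elliptic estimates, a subsequence would converge in $C^1_{loc}$ to a positive solution $W$. This contradicts the choice of $\zeta$.

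Now test $\lambda(g^-)$ with the function equal to $w^+$ on $\Omega$, to $v_j$ on the half necks, and to $0$ elsewhere.
\end{proof}

\begin{proposition}\label{mono}
Along a mixed flow $m$ and $\mu$ are nonincreasing, and $\mu'=-\cE/8\pi$ between switching times. In particular
\begin{equation}\label{budget}
\int_{t_0}^T\cE\,dt\le8\pi\,m(g(t_0)).
\end{equation}
\end{proposition}

\begin{proof}
For conformal Ricci flow this is \eqref{dm}. Along Ricci flow $\partial_tg\in C^k_{-2-\tau}$, so $m$ is constant. Perelman's first variation formula \cite[\S1.1]{P1} has no boundary terms here, and gives $\lambda'=2\int\langle\Ric,\Ric_f\rangle e^{-f}=2\cE$. Surgery does not change $m$, so Lemma \ref{surgery} covers surgeries, and \eqref{order} covers projections.
\end{proof}

\section{Manifolds with Small Mass and Dissipation}\label{sec3}

The product $m\cE$ is scale invariant. This section shows that its smallness controls the whole manifold.

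\subsection{Preliminaries}

We use three known results.

(a) \cite[Lemma 4.1 and Main Theorem]{HI} An admissible manifold has an exterior region $\M_{ext}$, diffeomorphic to $\R^3$ minus finitely many balls. Its boundary is minimal and minimizes area in its homology class in $\M_{ext}$. The boundary is empty if and only if $\M$ contains no closed minimal surface, and then $\M=\M_{ext}$. Each boundary sphere has area at most $16\pi m^2$, with equality only for the Schwarzschild exterior.

(b) \cite{BKKS} Let $u^i$ be harmonic on $\M_{ext}$, with Neumann boundary condition and $u^i-z^i\in C^k_{1-\tau}$. Then
\begin{equation}\label{bkks}
\int_{\M_{ext}}\frac{|\nabla^2u^i|^2}{|\nabla u^i|}\le16\pi m .
\end{equation}

(c) (\cite{Ya}; see also \cite[\S2.1]{DS}) For each $v>0$ there are $\epsilon,r>0$ with the following property. If a unit ball in a complete three-manifold has volume at least $v$, and $\|{\rm Rm}\|_{2}\le\epsilon$ on it, then its center has a harmonic chart over a Euclidean ball of radius $r$ in which $\frac12g_e\le g\le2g_e$ and $\|g\|_{W^{2,2}}\le C(v)$.

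On $\M_{ext}$ put
\[
u=(u^1,u^2,u^3),\qquad b^{ij}=\langle\nabla u^i,\nabla u^j\rangle-\delta^{ij},\qquad Q=|b|+(1-w).
\]
We say that $(\M,g)$ is \emph{$\eta$-Euclidean} if $\M=\M_{ext}$, the map $u:\M\to\R^3$ is a diffeomorphism, and $Q\le\eta$.

\subsection{The Gap Theorem}

\begin{proposition}\label{gap}
For each $\eta\in(0,\frac1{10}]$ there is $\epsilon(\eta)>0$ such that every admissible manifold with $m\cE\le\epsilon(\eta)$ is $\eta$-Euclidean.
\end{proposition}

\begin{proof}
Rescale so that $m$ and $\cE$ are both at most $\sqrt\epsilon$. We invert $u$ over the half spaces $H_a=\{y\in\R^3:y^1\ge a\}$. Let $I$ be the set of $a$ for which there is a continuous map $\sigma:H_a\to\M_{ext}$ with $u\circ\sigma={\rm id}$ and $Q\circ\sigma\le\eta$.

On $\partial\M_{ext}$ the three gradients are linearly dependent, so $Q\ge1$ there. Thus $\sigma$ maps into the interior, and it is an embedding with $\frac12g_e\le\sigma^*g\le2g_e$. Every point $y$ outside a large ball has exactly one preimage, at which $Q$ is small. So $I$ contains all large $a$, and $\sigma$ is unique when it exists.

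\smallskip
\emph{Claim. If $\epsilon$ is small and $a\in I$, then $Q\circ\sigma\le\eta/2$.}
\smallskip

By \eqref{bkks}, and since $4\int|\nabla w|^2\le\lambda\le16\pi m$, the Dirichlet integral of $Q\circ\sigma$ is at most $Cm$. The Sobolev inequality on a half space gives
\begin{equation}\label{L6}
\|Q\circ\sigma\|_{L^6(H_a)}\le Cm^{1/2}.
\end{equation}
It remains to bound the modulus of continuity of $Q$ near an arbitrary point $x=\sigma(y)$.

Consider the complete metric $\bar g=e^{2f}g$. By the conformal transformation law and Lemma \ref{weighted},
\[
\int\big(|{\rm Rm}[\bar g]|^2+|\bar\nabla^2f|^2+|\bar\nabla f|^4\big)\,d{\rm vol}[\bar g]\le C\cE ,
\]
where the norms are taken in $\bar g$. The unit $\bar g$-ball about $x$ contains $\sigma(H_a\cap B(y,\frac14))$, so its volume has a universal lower bound. By (c) there is a coordinate ball $B$ of universal radius, centered at $x$, in which $\bar g$ is bounded in $W^{2,2}$. We have $0\le f(x)\le1$ and $\|\partial f\|_{L^4(B)}\le C$. Hence $f$ is bounded on $B$, and then bounded in $W^{2,2}(B)$. Therefore, in these coordinates,
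\begin{equation}\label{chart}
C^{-1}g_e\le g\le Cg_e,\qquad\|g\|_{W^{2,2}(B)}+\|w\|_{W^{2,2}(B)}\le C .
\end{equation}

We next show that $\Sigma=\partial\M_{ext}$ misses $\frac12B$. By the minimizing property in (a), $|\Sigma\cap B_r|\le|\partial B_r|\le Cr^2$ for all coordinate balls $B_r\subset B$. The trace inequality of \cite{MZ} then gives $\int_\Sigma|F|\le C\int|\partial F|$ for $F$ supported in $\frac78B$. Apply it to a cutoff of $|\partial g|^4$. Since $\|\partial g\|_6^3\|\partial^2g\|_2\le C$, we obtain $\int_{\Sigma\cap\frac34B}|\partial g|^4\le C$. As $\Sigma$ is minimal for $g$, its Euclidean mean curvature is at most $C|\partial g|$, and so is bounded in $L^4$. By the monotonicity formula \cite[\S17]{Si}, a component of $\Sigma$ that meets $\frac12B$ has area at least a universal constant. This contradicts the bound $16\pi m^2$ when $\epsilon$ is small.

So $u^i$ is harmonic on $\frac12B$. By \eqref{bkks}, the function $|\nabla u^i|^{1/2}$ has bounded Dirichlet integral there. It is at most $2$ on $\sigma(H_a)\cap\frac12B$, whose measure is bounded below. The Poincar\'e--Sobolev inequality bounds $\nabla u^i$ in $L^3(\frac12B)$. By \eqref{chart}, $g$ and $w$ are bounded in $C^{1/2}$, and Schauder estimates for equations in divergence form bound $Q$ in $C^{1/2}(\frac14B)$. If $Q(x)>\eta/2$, it follows that $Q\circ\sigma>\eta/4$ on $H_a\cap B(y,c\eta^2)$. This contradicts \eqref{L6} for small $\epsilon$, and the claim is proved.

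By the claim and the inverse function theorem, applied along the compact part of $\partial H_a$ near which $\sigma$ is not already defined, $I$ is open. It is closed because the maps $\sigma$ are uniformly Lipschitz. Hence $I=\R$, and we obtain a map $\sigma:\R^3\to\M$. It is a proper local diffeomorphism, so it is onto.
\end{proof}

\subsection{Estimates on Almost Euclidean Manifolds}

Let $g$ be $\frac1{10}$-Euclidean. In the coordinates $u$, which are asymptotically flat of order $\tau$, the Green's function is at most $C/|x-y|$ \cite{LSW}. Together with Lemma \ref{weighted} and \eqref{bkks}, this gives, for functions $v$ decaying at infinity,
\begin{equation}\label{tools}
\begin{gathered}
\|v\|_6\le C\|\nabla v\|_2,\qquad\|v\|_\infty\le C\|\Delta v\|_1^{1/2}\|\Delta v\|_3^{1/2},\\
E\le C\cE,\qquad\|\partial g\|_2^2\le Cm .
\end{gathered}
\end{equation}
Every ball of radius $r$ has volume at least $r^3$. So, for small $\delta_0$, the manifold contains no $\delta_0$-neck at any scale, and \emph{no surgery can be performed on it}.

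\begin{lemma}\label{upper}
There is a universal $\eta_0\in(0,\frac1{24}]$ such that every $\eta_0$-Euclidean manifold satisfies $\mu\le C\|\Ric\|_{6/5}^2$.
\end{lemma}

\begin{proof}
The Bochner form of the Ricci tensor in harmonic coordinates is
\[
\tfrac12\Delta b^{ij}=\langle\nabla^2u^i,\nabla^2u^j\rangle+\Ric(\nabla u^i,\nabla u^j),
\]
and $|\nabla^2u|\le C|\nabla b|$. Multiplying by $b^{ij}$ gives
\[
\|\nabla b\|_2^2\le C\eta_0\|\nabla b\|_2^2+C\|\Ric\|_{6/5}\|b\|_6 .
\]
Hence $\|\nabla b\|_2\le C\|\Ric\|_{6/5}$. Up to terms quadratic in $\partial g$, the density $s\sqrt{\det g}$ is a divergence with flux $16\pi m$. So $|16\pi m-\int s|\le C\|\nabla b\|_2^2$. Finally
\[
\int s-\lambda=\int s(1-w)=4\|\nabla w\|_2^2,
\]
which is at most $C\|s\|_{6/5}^2$ by the H\"older and Sobolev inequalities.
\end{proof}

\section{Long Time Existence}\label{sec4}

We now show that smallness of $m\cE$ at one time persists along any mixed flow, and that it implies curvature bounds.

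\subsection{The Energy Estimate}

We first examine a projection $\hat g=\phi^4g$. Put $\psi=\phi^2$. The tensors $\Ric[g]$ and $\Ric[\hat g]+\psi^{-1}\hat\nabla^2\psi$ differ by a multiple of the metric. Pair them with $\psi\Ric[\hat g]$ and integrate with respect to $\hat g$. Since $\Ric[\hat g]$ is trace free and divergence free, the Cauchy--Schwarz inequality gives
\[
\int\psi|\Ric[\hat g]|_{\hat g}^2\,d{\rm vol}[\hat g]\le\int\psi|\Ric[g]|_{\hat g}^2\,d{\rm vol}[\hat g]=E(g).
\]
Moreover $\phi\ge w$ by the maximum principle. Hence
\begin{equation}\label{jump}
E(\hat g)\le(\inf\phi)^{-2}E(g)\le(\inf w)^{-2}E(g).
\end{equation}

Projections may be arbitrarily frequent, so we must add up their effects. Along Ricci flow $(\partial_t-\Delta)s=2|\Ric|^2$ and the volume form is nonincreasing. Therefore $\frac d{dt}\|s\|_r\le2\|\Ric\|_{2r}^2$ for $r\ge1$. Suppose that $t_{j-1}<t_j$ are consecutive projection times and that the flow is $\eta_0$-Euclidean between them. Since $s=0$ at time $t_{j-1}$, \eqref{tools} shows that the scalar curvature just before $t_j$ and the conformal factor $\phi_j$ satisfy
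\begin{equation}\label{step}
\begin{gathered}
\|s\|_1\le2\int_{t_{j-1}}^{t_j}E,\qquad\|s\|_3\le C\int_{t_{j-1}}^{t_j}D,\\
\|1-\phi_j\|_\infty\le C\Big(\int_{t_{j-1}}^{t_j}E\Big)^{1/2}\Big(\int_{t_{j-1}}^{t_j}D\Big)^{1/2}.
\end{gathered}
\end{equation}

\begin{proposition}\label{persist}
There is $\epsilon_0>0$ with the following property. If a mixed flow has $m\cE\le\epsilon_0$ at a time $t_0$, then on $(t_0,T)$ it is $\eta_0$-Euclidean and has no surgery, and
\[
\sup_{[t_0,T)}E+\int_{t_0}^TD\le C\cE(t_0),\qquad\int_{t_0}^TE\le Cm(g(t_0)).
\]
\end{proposition}

\begin{proof}
Write $m_*=m(g(t_0))$ and $X(t)=\sup_{[t_0,t]}E+\int_{t_0}^tD$. By Proposition \ref{gap} and \eqref{tools}, $E(t_0)\le C\cE(t_0)$.

Fix a small $\epsilon_1\le\epsilon(\eta_0)$ and suppose that $m_*X(t)\le\epsilon_1$. Since $m\le m_*$ and $\cE\le E$, the flow is $\eta_0$-Euclidean on $[t_0,t]$. So it has no surgery there, and $\int_{t_0}^tE\le Cm_*$ by \eqref{budget}. By \eqref{tools},
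\[
\int|\Ric|^3\le CE^{3/4}D^{3/4},\qquad\|p\|_\infty\le CE^{1/2}D^{1/2}.
\]
The last two terms of \eqref{ev0} are $L^2$-orthogonal to $\Ric$. Thus, between switching times,
\[
E'\le-2D+C\int|\Ric|^3+C\|p\|_\infty E\le-D+CE^3 .
\]
By \eqref{jump}, the first projection after $t_0$ increases $E$ by at most $3\eta_0X$. By \eqref{step} and the Cauchy--Schwarz inequality, all later ones together increase it by at most $C(m_*X)^{1/2}X$. Therefore
\[
X\le2\big(E(t_0)+Cm_*X^2+3\eta_0X+C(m_*X)^{1/2}X\big)\le2E(t_0)+\tfrac12X
\]
if $\epsilon_1$ is small. So $m_*X\le\epsilon_1$ implies $X\le4E(t_0)$.

As long as this bound holds, $X$ is continuous except at projections, where it at most doubles by \eqref{jump}. Choose $\epsilon_0$ so that $8m_*E(t_0)<\epsilon_1$. Then the bound holds on all of $[t_0,T)$.
\end{proof}

\subsection{Curvature Estimates}

\begin{lemma}\label{smooth}
There is $\epsilon_2>0$ with the following property. Suppose that a Ricci flow or conformal Ricci flow on $[t_1,t_2]$ is $\eta_0$-Euclidean, with $E\le E_*$ and $E_*^2(t_2-t_1)\le\epsilon_2$. Then
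\[
|\nabla^k\Ric|+|\nabla^kp|\le C_kE_*^{1/2}(t-t_1)^{-3/4-k/2}\qquad(k\ge0).
\]
\end{lemma}

\begin{proof}
Let $K(t)=\sup_\M(|\Ric|+p)$ and $E_k=\|\nabla^k\Ric\|_2^2$. Consider first an $\eta_0$-Euclidean flow on $[0,1]$ with $K\le2$. By Hamilton's interpolation inequalities \cite[\S12]{Ha}, the quadratic terms in \eqref{evk} have $L^2$ norm at most $C_k(E_k^{1/2}+\|\nabla^kp\|_2)$ for $k\ge1$, and at most $CE^{1/2}$ for $k=0$. The tensor $\Delta\nabla^kp$ is a sum of terms of the same form. Integrating by parts,
\[
\|\nabla p\|_2^2\le E,\qquad\|\nabla^{k+1}p\|_2^2\le C_k\big(E_k+\|\nabla^kp\|_2^2\big)\quad(k\ge1).
\]
Thus $\|\nabla^{k+1}p\|_2^2\le C_k\sum_{j\le k}E_j$, and \eqref{evk} gives
\[
E_k'\le-E_{k+1}+C_k\sum_{j\le k}E_j .
\]
So $F=\sum_{j\le k}t^jE_j/j!$ satisfies $F'\le C_kF$. By Sobolev embedding,
\begin{equation}\label{unit}
|\nabla^k\Ric|+|\nabla^kp|\le C_kE(0)^{1/2}\qquad\text{at time }1.
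\end{equation}

In the general case, let $(t-t_1)K(t)$ attain its maximum at $t^*$, and suppose that this maximum exceeds $2$. Then $K\le2K(t^*)$ on $[t^*-K(t^*)^{-1},t^*]$. Rescale this interval parabolically to $[0,1]$. The rescaled flow has $E\le\epsilon_2^{1/2}$ and $K(1)=1$, which contradicts \eqref{unit} for small $\epsilon_2$. Hence $K(t)\le2/(t-t_1)$. Rescaling $[\frac12(t_1+t),t]$ to $[0,1]$ and applying \eqref{unit} proves the lemma.
\end{proof}

\begin{theorem}\label{eventual}
There is a universal $\Lambda$ such that a mixed flow of initial mass $m_0$ has the following properties at every time $t\ge\Lambda m_0^2$ at which it is defined.
\begin{enumerate}
\item It is $\eta_0$-Euclidean, no surgery occurs, $m\cE\le\epsilon_0$, and $E\le Cm_0/t$.
\item If it is a Ricci flow or a conformal Ricci flow on $[t/2,t]$, then
\[
|\nabla^k\Ric|+|\nabla^kp|\le C_km_0^{1/2}t^{-5/4-k/2}\qquad(k\ge0).
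\]
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{budget} there is $t_0<t/2$ with $\cE(t_0)\le32\pi m_0/t$. For large $\Lambda$, Proposition \ref{persist} applies at $t_0$ and gives $E\le Cm_0/t$ on $[t/2,t]$. Part (1) follows. Part (2) follows from Lemma \ref{smooth}, since $(Cm_0/t)^2t\le C^2/\Lambda$.
\end{proof}

Theorem \ref{D} is a special case.

\section{ADM Mass at Large Time}\label{sec5}

Convergence of the metric does not by itself imply that the mass tends to zero, as Ricci flow shows. Here we prove that the weighted mass cannot escape to infinity. We then turn to the sharp lifespan.

\subsection{Decay of the Mass}

\begin{theorem}\label{decay}
Let a mixed flow be defined on $[0,\infty)$. For each $\eta>0$ it is $\eta$-Euclidean at all large times, and $\mu(g(t))=O(t^{-\gamma})$ for every $\gamma\in(0,\tau-\frac12)$.
\end{theorem}

\begin{proof}
The first statement follows from Theorem \ref{eventual} and Proposition \ref{gap}. Define $q\in(1,\frac65)$ by $3/q=\gamma+\frac52$. Since $q(2+\tau)>3$, the norm $N=\|\Ric\|_q$ is finite at each time. We show that it is bounded for large $t$. Constants may now depend on $\gamma$ and on the flow.

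Put $1/q_1=1/q-1/6$ and $1/q_2=1/q-1/2$. In the coordinates $u$ we have $\Delta=g^{ij}\partial_i\partial_j$. For large $t$ the coefficients are so close to $\delta^{ij}$ that the Calder\'on--Zygmund inequality $\|\partial^2v\|_r\le C\|\Delta v\|_r$ holds for $r=q,q_1$ and $v\in C^2_{-\tau}$. We also have
\[
\|\partial v\|_{q_2}\le C\|\partial^2v\|_{q_1},\qquad\|\partial g*\partial v\|_q\le C\|\partial g\|_2\|\partial v\|_{q_2}.
\]
Together with \eqref{tools}, these give
\begin{equation}\label{CZ}
\|\nabla^2v\|_q+\|\nabla v\|_{q_2}+\|v\|_\infty\le C\big(\|\Delta v\|_1+\|\Delta v\|_3\big).
\end{equation}

Apply Kato's inequality to \eqref{ev0}, multiply by $|\Ric|^{q-1}$ and integrate. The volume form is nonincreasing. Using \eqref{CZ} for $p$, we find that between switching times
\[
N'\le C\big(\|\Ric\|_{2q}^2+\|\nabla^2p\|_q+\|p\|_\infty N\big)\le C(E+D)(1+N).
\]
A projection changes the Ricci tensor by $O(|\nabla^2\phi|+|\nabla\phi|^2)$. Here
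\[
\||\nabla\phi|^2\|_q\le\|\nabla\phi\|_2\|\nabla\phi\|_{q_2},
\]
and $\|\nabla\phi\|_2^2\le2\pi m_0$ by \eqref{drop}. So, by \eqref{CZ} and \eqref{step}, each projection at a large time $t_j$, except possibly the first, multiplies $1+N$ by at most $1+C\int_{t_{j-1}}^{t_j}(E+D)$. By Proposition \ref{persist}, $E+D$ is integrable for large $t$. Hence $N$ is bounded.

Lemma \ref{upper} and H\"older's inequality now give
\[
\mu\le CN^{\frac2{1+\gamma}}E^{\frac\gamma{1+\gamma}}\le C\cE^{\frac\gamma{1+\gamma}}.
\]
By Proposition \ref{mono}, $\mu'\le-c\mu^{1+1/\gamma}$ between switching times, and $\mu$ never jumps up. Therefore $\mu=O(t^{-\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorems \ref{eventual} and \ref{decay}. On $[kh,(k+1)h)$, $k\ge1$, the mass is constant. It equals $\mu(g(kh))$, because $g(kh)$ is scalar flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
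In both cases $m\cE\le\epsilon_0$ at some time before $T$. By Proposition \ref{persist}, the flow then stays $\eta_0$-Euclidean with $E$ bounded. If $T$ were finite, Lemma \ref{smooth} would bound all derivatives of $\Ric$ and $p$ near $T$, and the flow would extend by the criterion after Lemma \ref{asym}. So $T=\infty$.

The bounds in Theorem \ref{eventual}(2) are integrable in time. Hence $g(t)$ converges in every $C^k(\M)$, and the limit is flat. The statements about the mass follow from Theorem \ref{decay} and \eqref{dm}.
\end{proof}

\begin{corollary}\label{continue}
Let $g_0$ be any scalar flat admissible metric and let $h>0$. There is a mixed flow from $g_0$, defined on $[0,\infty)$, that solves \eqref{crf} outside at most $1+\Lambda m_0^2/h$ intervals of length $h$. It converges smoothly to Euclidean space, and its mass decreases to zero.
\end{corollary}

\begin{proof}
Run \eqref{crf}. Shortly before a singular time, perform one step of the mass-decreasing flow and then resume \eqref{crf}. By Theorems \ref{eventual}(1) and \ref{B}, no singular time exceeds $\Lambda m_0^2$. Theorem \ref{B} applies to the last phase.
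\end{proof}

\subsection{The Sharp Lifespan}

Corvino \cite{Co} showed that a closed minimal surface forces a lower bound, in terms of the mass, for the maximum of the curvature. We need a sharp integral bound. We obtain it from inverse mean curvature flow, which Huisken and Koerber \cite{HK} also used to estimate integrals of the Ricci curvature.

\begin{proposition}\label{sharp}
If a scalar flat admissible manifold contains a closed minimal surface, then
\[
m\int_\M|\Ric|^2\ge\frac{16\pi}5 .
\]
Equality holds only for the Schwarzschild metric on $\mathbb{RP}^3$ minus a point.
\end{proposition}

\begin{proof}
Let $\Sigma_\ell$, $\ell\ge0$, be the weak inverse mean curvature flow from a component $\Sigma_0$ of $\partial\M_{ext}$, with the finitely many jumps over the other components described in \cite[\S6]{HI}. Put $y(\ell)=\frac1{16\pi}\int_{\Sigma_\ell}H^2$. We use the following facts from \cite[\S\S4--7]{HI}.
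\begin{enumerate}
\item The surfaces $\Sigma_\ell$ are connected and their areas tend to infinity. For almost every $\ell$, $H>0$ almost everywhere and the Gauss--Bonnet formula holds.
\item As measures, $dy\le\frac12\big(\frac12\chi(\Sigma_\ell)-y\big)d\ell$.
\item The Hawking mass $m_H=(|\Sigma_\ell|/16\pi)^{1/2}(1-y)$ lies in $(0,m]$.
\end{enumerate}
In particular $y(0)=0$, $y<1$ and $y\to1$. Let $S$ be the set of $\ell$ for which $\Sigma_\ell$ is a sphere. Then $dy\le\frac12(1-y)\mathbf 1_S\,d\ell$.

Since $s=0$, the sectional curvature of the plane tangent to $\Sigma_\ell$ is $-\Ric(\nu,\nu)$, and $|\Ric|^2\ge\frac32\Ric(\nu,\nu)^2$. For almost every $\ell\in S$, the Gauss--Bonnet formula gives $-\int_{\Sigma_\ell}\Ric(\nu,\nu)\ge4\pi(1-y)$. By (3),
\[
\int_{\Sigma_\ell}H\le(16\pi y|\Sigma_\ell|)^{1/2}\le\frac{16\pi m\sqrt y}{1-y}.
\]
The Cauchy--Schwarz inequality therefore gives
\[
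\int_{\Sigma_\ell}\frac{|\Ric|^2}H\ge\frac{3\pi}{2m}\,\frac{(1-y)^3}{\sqrt y}.
\]
By the coarea formula,
\[
E\ge\frac{3\pi}{2m}\int_S\frac{(1-y)^3}{\sqrt y}\,d\ell\ge\frac{3\pi}m\int_0^1\frac{(1-y)^2}{\sqrt y}\,dy=\frac{16\pi}{5m}.
\]

Suppose that equality holds. Then $m_H=m$ almost everywhere on $S$, and $\Ric=0$ outside the exterior region. Since $y>0$ almost everywhere, $S$ has positive measure in every interval $(0,\ell)$. Letting $\ell\to0$ gives $|\Sigma_0|\ge16\pi m^2$. So $\M_{ext}$ is the Schwarzschild exterior, by (a). Its Ricci curvature does not vanish on the boundary, so it must cover all of $\M$. Hence $\M$ is obtained by identifying the boundary sphere under a free isometric involution, which is the antipodal map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By (a), each $g(t)$ contains a closed minimal surface. Proposition \ref{sharp} and \eqref{dm} give
\[
\frac d{dt}m^2=-\frac{mE}{4\pi}\le-\frac45 .
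\]
Since $m>0$, we get $T\le\frac54m_0^2$. If $T=\frac54m_0^2$, equality holds in Proposition \ref{sharp} at all times, in particular for $g_0$.

It remains to see that the bound is attained. By scaling we may take $m_0=1$, so that
\[
g_0=(1-2/r)^{-1}dr^2+r^2g_{S^2},\qquad r\ge2,
\]
with antipodal points of $\{r=2\}$ identified. The function and the vector field
\[
p_0=\frac2{5r}+\frac1{5r^2}+\frac1{5r^3},\qquad Y=\frac{r-2}5\Big(2+\frac2r+\frac3{r^2}\Big)\frac\partial{\partial r}
\]
are smooth on this manifold. The radial and tangential Ricci curvatures are $-2r^{-3}$ and $r^{-3}$, and direct computation gives
\[
2\Delta p_0=-6r^{-6}=-|\Ric|^2,\qquad\Ric+p_0g_0=\tfrac25g_0-\tfrac12\mathcal L_Yg_0 .
\]
Let $\Psi_t$ be the flow of $(1-\frac45t)^{-1}Y$. Then $g(t)=(1-\frac45t)\Psi_t^*g_0$ solves \eqref{crf} on $[0,\frac54)$, and it has the required asymptotics by Lemma \ref{asym}.
\end{proof}

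\end{document}
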